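\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cW}{{\mathcal W}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Global convergence of Newton's method for systems]{On the global convergence of Newton's method for complex polynomial systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Newton's iteration, without damping or homotopy, for random systems of $n\ge2$ complex polynomials of degree $d$ in $n$ variables, with the unitarily invariant Gaussian distribution. For fixed $n$, we show that with high probability almost all of the $d^n$ roots have basins of measure at least $d^{-n}(\log d)^{-O(1)}$, and that they are found from $d^n(\log d)^{O(1)}$ starting points with $d+O(\log|\log\eps|)$ iterations each. Both counts are optimal for these starting points up to powers of $\log d$. Bounds of this kind were previously known only in one variable. We also show that one root is found with a number of iterations that is polynomial in $n$ and independent of $d$, as soon as $d$ exceeds a fixed power of $n$. Some restriction on the systems is necessary: in contrast to the case $n=1$, no finite set of starting points finds all roots of all normalized systems.
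\end{abstract}
\maketitle

\section{Introduction}

Newton's method
\[
N_f(z)=z-Df(z)^{-1}f(z)
\]
is the standard tool for solving a system of equations $f(z)=0$ once an approximate solution is available. It is also commonly run without one: one picks a point, iterates, and tries another point if nothing happens. A theory of this procedure has to say how many starting points are needed, and how long each of them must be iterated.

For a single complex polynomial of degree $d$ with roots in the unit disk, both questions have good answers. Hubbard, Schleicher and Sutherland \cite{HSS} constructed $O(d\log^2d)$ points from which all roots of all such polynomials are found; see also \cite{BLS}. Schleicher \cite{Sch} bounded the number of iterations by a small power of $d$. Bilarev, Aspenberg and Schleicher \cite{BAS} showed that for random roots the successful orbits need $O(d^2\log^4d+d\log|\log\eps|)$ iterations altogether to reach precision $\eps$. These results rest on the Riemann map of an immediate basin, a tool that is confined to dimension one.

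In several variables, the global dynamics of $N_f$ has been studied mainly for two quadratic equations, where the topology of the basins is already intricate \cite{HP,Ro}. The quantitative theory deals with other algorithms, namely damped Newton methods \cite{HS,Sm} and path following \cite{Re,SS,AS}. It has led to the solution of Smale's 17th problem \cite{BP,BC,La1}, and to an algorithm of Lairez \cite{La2} whose average number of continuation steps is polynomial in $n$ and $d$. In path following, each Newton step is applied to an auxiliary system from within a region of quadratic convergence. For the iteration of $N_f$ itself we know of no general estimate beyond the local theory. For a typical system this provides a ball of radius about $1/d$ around each root, and so it calls for about $d^{2n}$ starting points.

We answer both questions for random systems of large degree, in the model used for Smale's problem. A \emph{Gaussian system} $f=(f_1,\dots,f_n)$ of degree $d\ge2$ consists of independent centered complex Gaussian polynomials with
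\[
\E f_i(z)\overline{f_i(w)}=(1+\langle z,w\rangle)^d .
\]
It has $d^n$ simple roots almost surely. Their expected distribution is $d^n\mu$, where $d\mu=n!\,\pi^{-n}(1+|z|^2)^{-n-1}d\vol$ is the Fubini--Study probability measure. A point $z$ is an \emph{approximate zero} for a root $\alpha$ if $|z-\alpha|\le1$ and $|N_f^j(z)-\alpha|\le2^{1-2^j}|z-\alpha|$ for all $j\ge0$. We say that $z$ \emph{finds $\alpha$ in $T$ steps} if $N_f^k(z)$ is an approximate zero for $\alpha$ for some $k\le T$. Precision $\eps$ then takes $O(\log|\log\eps|)$ further steps.

\begin{theorem}[Almost All Roots]\label{Thm:Main}
For every $n\ge2$ there is a constant $C$ with the following property. Let $0<\delta<1/2$, put $A=(\delta^{-1}\log d)^C$, and suppose that $A\le d$. Choose $\lceil Ad^n\rceil$ starting points with distribution $\mu$, independently of each other and of a Gaussian system $f$ of degree $d$. Then with probability at least $1-\delta$, at least $(1-\delta)d^n$ roots $\alpha$ of $f$ have both of the following properties:
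\begin{enumerate}
\item[(a)] the points that find $\alpha$ in $d$ steps have $\mu$-measure at least $1/(Ad^n)$;
\item[(b)] one of the starting points finds $\alpha$ in $d$ steps.
\end{enumerate}
\end{theorem}

The total number of iterations, unsuccessful orbits included, is therefore
\[
O\bigl(Ad^{n}(d+\log|\log\eps|)\bigr).
\]
Up to logarithms, the cost per root is the same in every dimension as in \cite{BAS}. If only one root is wanted, the dependence on the dimension is polynomial.

\begin{theorem}[One Root in Polynomially Many Iterations]\label{Thm:One}
There is an absolute constant $C$ with the following property. Let $n\ge2$, $0<\delta<1/2$, $A=(n/\delta)^C$ and $d\ge A$. Then there is a set of at most $A$ points in $\C^n$, depending only on $n,d,\delta$, such that for a Gaussian system of degree $d$, with probability at least $1-\delta$, one of these points finds a root in $A$ steps.
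\end{theorem}

The proof gives a simple random construction of this set. Our last result explains why the first two are probabilistic: the theorem of \cite{HSS} fails in several variables.

\begin{theorem}[No Universal Set]\label{Thm:Worst}
Let $n,d\ge2$. For every finite set $\mathcal S\subset\C^n$ there is a system of degree $d$ with $d^n$ simple roots, all in the unit ball, such that at most $d$ roots are limits of Newton orbits starting in $\mathcal S$.
\end{theorem}

\begin{remark}[What Is Not Proved]
The powers of $d$ in Theorem~\ref{Thm:Main} are sharp (Remark~\ref{Rem:Optimal}), but the exponents $C$ are large and we have not optimized them. One may take for $\delta$ a small negative power of $d$; we do not prove that \emph{all} roots are found. We also do not know whether Theorem~\ref{Thm:One} holds for small degrees, which path following does cover.
\end{remark}

\begin{remark}[Sources of the Method]
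Measuring a basin by its channels towards infinity is the idea of \cite{HSS}, and bounding orbits by the area they occupy is that of \cite{Sch,BAS}. Our local model reflects the pairing of zeros and critical points of random polynomials in one variable \cite{Ha}. Lemma~\ref{Lem:Regular} integrates a condition number along a path, as is customary in path following \cite{SS,La2}. Near independence of distant parts of a Gaussian analytic function is used in \cite{NSV} to study the basins of a gradient flow. Invariant lines through roots, on which Theorem~\ref{Thm:Worst} is based, appear in \cite{HP}.
\end{remark}

\section{Channels for Newton's method in several variables}
\label{Sec:Channels}

This section is deterministic. We give a condition on a root under which a thin piece of its basin can be followed for a long way, and we estimate the volume of this piece.

Put $\varphi(z)=\frac d2\log(1+|z|^2)$. We write $\dist_{FS}$ for the Fubini--Study distance, so that
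\[
\cos^d\dist_{FS}(z,w)=|1+\langle z,w\rangle|^de^{-\varphi(z)-\varphi(w)} .
\]
We shall often use that $\cos\theta\le e^{-\theta^2/2}$ on $[0,\pi/2]$. The Euclidean ball of radius $R$ about $0$ is $B_R$.

To each point $c\ne0$ we attach a \emph{chart}. After a unitary rotation, $c=(\rho,0,\dots,0)$ with $\rho>0$. For $x=(t,y)\in\C\times\C^{n-1}$ let
\[
L=1-\frac{\rho t}{\sqrt d},\qquad
\Phi(x)=\frac1L\Bigl(\rho+\frac t{\sqrt d},\ \sqrt{1+\rho^2}\,\frac y{\sqrt d}\Bigr),\qquad
g=\frac{L^d\,f\circ\Phi}{(1+\rho^2)^{d/2}} .
\]
Up to scaling by $\sqrt d$, the map $\Phi$ is a unitary map of projective space. In particular $\Phi(B_R)$ is the Fubini--Study ball of radius $\arctan(R/\sqrt d)$ about $c$. With $\kappa(x)=(1+|x|^2/d)^{d/2}$ we have
\begin{equation}\label{Eq:Chart}
|g|/\kappa=(|f|e^{-\varphi})\circ\Phi,\qquad
\varphi\circ\Phi=\varphi(c)+\log\kappa-d\log|L| .
\end{equation}
We identify $x$ with $\Phi(x)$, but volumes and balls in a chart refer to $x$. Inserting the identity $\Phi(x')-\Phi(x)=\frac{L(x)}{L(x')}D\Phi(x)(x'-x)$ into the equation for the Newton step shows that $N_f$ becomes
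\begin{equation}\label{Eq:Newton}
N(x)=x-(Dg+\Lambda\,g\otimes dt)^{-1}g,\qquad
\Lambda=\frac\lambda L,\qquad \lambda=\frac{(d-1)\rho}{\sqrt d}.
\end{equation}
Moreover, $Df$ is invertible exactly when $Dg+\frac d{d-1}\Lambda\,g\otimes dt$ is.

We use three parameters $Q,R,P$ subject to
\begin{equation}\label{Eq:Standing}
n\le Q\le R,\qquad \max(4R,\rho)\le P,\qquad P^{c_0}\le\lambda\le e^P ,
\end{equation}
where $c_0$ is a large absolute constant. Up to the end of Section~\ref{Sec:One}, all constants in $O(\cdot)$ are absolute and do not depend on $c_0$. On $B_{4R}$ we have $\Lambda=\lambda+O(P^3)$, and $\sqrt d\,\Phi$ is bi-Lipschitz with constant $P^{O(1)}$. We write
\[
g=(g_1,\hat g),\qquad \|g\|=\sup_{B_{3R}}|g|/\kappa,\qquad B'=B_{(1+1/n)R}.
\]

\begin{definition}[Regular Directions]
The direction $e_1$ is \emph{regular} at a root $\alpha\in B_R$ of $g$ if $\|g\|\le P$ and there is a path $\gamma\colon[0,Q]\to B'\cap\{\hat g=0\}$ with $\gamma(0)=\alpha$ and $t(\gamma(s))=t(\alpha)+s$, such that at each point $\gamma(s)$
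\[
\|(D_y\hat g)^{-1}\|\le P/\kappa\qquad\text{and}\qquad |g_1|\ge s\kappa/P .
\]
Its \emph{weight} $J$ is the value of $|g_1|^{2n-2}/|\det D_y\hat g|^2$ at $\gamma(Q)$. For any other direction in the projective space of the target, regularity and weight are defined by rotating it to $e_1$ by a unitary map. Directions that are not regular have weight $0$.
\end{definition}

\begin{definition}[Captured Points]
Let $c_1$ be a large absolute constant. A point $x$ is \emph{captured} by a root $\alpha\in B_R$ if the following holds whenever $|\tilde x-x|\le\lambda^{-c_1}$ and $\tilde g$ is a system of degree at most $d$ with $\|\tilde g-g\|\le\lambda^{-c_1}$: under the map \eqref{Eq:Newton} for $\tilde g$, the point $\tilde x$ finds a root in $4\lambda Q$ steps, and this root is $\alpha$ if $\tilde g=g$. We denote by $S(\alpha)$ the set of points captured by $\alpha$ in the slab
\[
Z(\alpha)=\bigl\{x\in B_{(1+2/n)R}: |t(x)-t(\alpha)-Q|\le P^{c_1}/\lambda\bigr\}.
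\]
\end{definition}

It will be important that $Z(\alpha)$ depends on the position of $\alpha$ only, and not on $g$. Let $\sigma$ be the unitarily invariant probability measure on directions.

\begin{lemma}[Volume of a Channel]\label{Lem:Channel}
For suitable $c_0$ and $c_1$, every root $\alpha\in B_R$ satisfies
\[
\vol S(\alpha)\ge\frac{P^{-O(1)}}{\lambda^2}\,\frac{\pi^{n-1}}{(n-1)!}\int J\,d\sigma .
\]
\end{lemma}

\begin{proof}
Until the last step we assume that $e_1$ is regular.

\emph{Step 1: coordinates.} Since $|\nabla\log\kappa|\le P$ on $B_{3R}$, the Cauchy estimates bound the derivatives of $g$ of any fixed order by $P^{O(1)}\kappa$ on $B_{2R}$. Apply the implicit function theorem at the points of $\gamma$ to the equation $\hat g=ug_1$, with parameter $u\in\C^{n-1}$. The local solutions fit together by uniqueness. They give a radius $r_1=P^{-O(1)}$ and a holomorphic solution
\[
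\Gamma(s,u)=(t(\alpha)+s,\,y(s,u)),\qquad \dist(s,[0,Q])<r_1,\quad|u|<r_1,
\]
with $\Gamma(s,0)=\gamma(s)$ on $[0,Q]$. Its first two derivatives are bounded by $P^{O(1)}$, and for given $(s,u)$ there is no other solution within distance $r_1$. In particular $\Gamma(0,u)=\alpha$. Hence
\[
g(\Gamma(s,u))=s\,q(s,u)\,(1,u)
\]
with $q$ holomorphic, and $|q(s,0)|\ge\kappa/P$ on $[0,Q]$. Differentiating the equation gives $\det D\Gamma=g_1^{n-1}/\det(D_y\hat g-u\,D_yg_1)$. After replacing $r_1$ by a smaller power of $1/P$, the Cauchy estimates therefore yield $|q|\ge\kappa/2P$ and $|Dq/q|\le P^{O(1)}$ everywhere, and
\begin{equation}\label{Eq:DetGamma}
|\det D\Gamma|^2\ge J/2\qquad\text{for }|s-Q|<r_1 .
\end{equation}
For $s\ne0$ the map $\Gamma$ is injective, with inverse $s=t-t(\alpha)$, $u=\hat g/g_1$.

Now fix $r=P^{-O(1)}$ so small that $r\le r_1/100Q$ and $r\log\lambda\le1$, and small enough for Step~5. We write $\vartheta$ for bounds of the form $P^{O(1)}/\lambda$. By the choice of $c_0$, these are as small as we need compared to powers of $r$.

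\emph{Step 2: the Newton map.} Put $w=\lambda s=e^\zeta$. Let $\Omega_i$ be the set of $(\zeta,u)$ for which $|u|$ and the distance from $\zeta$ to $(-\infty,\log\lambda Q]$ are less than $ir$. Take $(\zeta,u)\in\Omega_4$ and $x=\Gamma(s,u)$, and let
\[
H=(\Lambda+\partial_sq/q)/\lambda=1+O(\vartheta).
\]
Since $\arg w$ is small, $|1+Hw|\ge(1+|w|)/2$. The matrix in \eqref{Eq:Newton} sends $\partial_s\Gamma$ to $q(1+Hw)(1,u)$, and it sends $\partial\Gamma/\partial u_i$ to $sq\,e_{i+1}$ plus a multiple of $(1,u)$. So it is invertible, with inverse bounded by $\lambda^{O(1)}/\kappa$ if $|s|\ge\lambda^{-2}$. The same holds with $\frac d{d-1}\Lambda$ in place of $\Lambda$. We obtain
\[
N(x)=x-\tau\,\partial_s\Gamma,\qquad \tau=\frac s{1+Hw}.
\]
The new value of $s$ is $s'=s-\tau=sHw/(1+Hw)$. Thus
\[
\lambda s'=\frac{w^2}{1+w}\Bigl(1+\frac{H-1}{1+Hw}\Bigr),\qquad
\frac{\tau^2}{s'}=\frac1{\lambda H(1+Hw)} .
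\]
By Taylor's formula $N(x)=\Gamma(s',u)+O(P^{O(1)}|\tau|^2)$, so
\[
g(N(x))=s'q(s',u)\bigl((1,u)+O(\vartheta/(1+|w|))\bigr).
\]
By local uniqueness, $N(x)=\Gamma(s',u')$ with $u'=u+O(\vartheta/(1+|w|))$. In the coordinates $(\zeta,u)$ the Newton map therefore reads
\begin{equation}\label{Eq:Model}
\mathcal N(\zeta,u)=(m(\zeta),u)+E(\zeta,u),\qquad m(\zeta)=2\zeta-\log(1+e^\zeta),
\end{equation}
with $E$ holomorphic. By the Cauchy estimates, $|E|+\|DE\|\le\vartheta/(1+|w|)$ on $\Omega_3$.

\emph{Step 3: a model orbit.} Define $k$ and $w_k>\dots>w_0>0$ by
\[
w_k=\lambda Q,\qquad w_{j-1}=w_j^2/(1+w_j),\qquad w_0\le r<w_1 .
\]
A step from $w_j\ge1/2$ subtracts at least $1/3$, and always $w_{j-1}\le w_j^2$. Hence $k\le4\lambda Q$, $w_0\ge r^2/2$, and
\begin{equation}\label{Eq:Sums}
\sum_j(1+w_j)^{-1}=O(\log\lambda),\qquad \sum_j(1+w_j)^{-2}=O(\log P).
\end{equation}
We have $m'=(2+w)/(1+w)$ and $(2+w_{j-1})/(1+w_j)=1+(1+w_j)^{-2}$. Therefore
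\[
K:=\prod_{j=1}^km'(\log w_j)=\frac{2+w_k}{2+w_0}\prod_{j=1}^k\bigl(1+(1+w_j)^{-2}\bigr)
\]
satisfies $\lambda/3\le K\le P^{O(1)}\lambda$. On the disk $|\zeta-\log w_j|\le3r$ we have
\begin{equation}\label{Eq:mprime}
\operatorname{Re}m'>1,\qquad m'=m'(\log w_j)+O\bigl(r/(1+w_j)\bigr).
\end{equation}
In particular, a $1$-Lipschitz branch of $m^{-1}$ maps the disk for $j-1$ into the disk for $j$.

\emph{Step 4: pulling back.} Let $p_0$ range over
\[
V=\{|\zeta-\log w_0|<r,\ |u|<(1-1/n)r\}.
\]
Given $p_{j-1}=(\zeta_{j-1},u_{j-1})$, the contraction principle and \eqref{Eq:Model} give a point $p_j$ with $\mathcal N(p_j)=p_{j-1}$ within distance $2\vartheta/(1+w_j)$ of $(m^{-1}(\zeta_{j-1}),u_{j-1})$. These errors add up to $O(\vartheta\log\lambda)<r/n$. So the construction continues up to $j=k$, with $|\zeta_j-\log w_j|<2r$ and $|u_j|<r$ throughout. By \eqref{Eq:Sums}, \eqref{Eq:mprime} and $r\log\lambda\le1$,
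\[
|\det D\mathcal N^k(p_k)|=O(K),\qquad
|\zeta_k-\log w_k|=O(r/K+\vartheta\log\lambda).
\]
The second estimate shows that $p_k$ represents a point of $Z(\alpha)$. The first, together with \eqref{Eq:DetGamma}, shows that these points fill a set whose volume in $x$ is at least
\begin{equation}\label{Eq:OneDirection}
\frac{J\vol V}{O(K^2)}\ge\frac{P^{-O(1)}}{\lambda^2}\,\frac{\pi^{n-1}r^{2n-2}}{(n-1)!}\,J .
\end{equation}

\emph{Step 5: these points are captured.} Let $\|\tilde g-g\|\le\eta=\lambda^{-c_1}$. The bounds for $(D_y\hat g)^{-1}$ and $q(0,0)$ give $\|Dg(\alpha)^{-1}\|\le P^{O(1)}/\kappa$. So $\tilde g$ has a root $\tilde\alpha$ within distance $P^{O(1)}\eta$ of $\alpha$, and for $|x-\tilde\alpha|\le1/10\lambda$
\[
v:=D\tilde g(x)^{-1}\tilde g(x)=x-\tilde\alpha+O(P^{O(1)}|x-\tilde\alpha|^2).
\]
There the Newton map for $\tilde g$ is $\tilde N(x)=x-v/(1+\Lambda v_1)$, whence $|\tilde N(x)-\tilde\alpha|\le P^{O(1)}\lambda|x-\tilde\alpha|^2$. As $\sqrt d\,\Phi$ is bi-Lipschitz, a ball of radius $P^{-O(1)}/\lambda$ about $\tilde\alpha$ consists of approximate zeros. The points of $V$ are within distance $P^{O(1)}r/\lambda$ of $\alpha$. Neither exponent depends on $r$, so for small $r$ they lie in the concentric ball of half the radius.

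Along the orbit $p_k,\dots,p_0$ we have $|s|\ge2\lambda^{-2}$. Hence, on balls of radius $\lambda^{-O(1)}$ about its points, the change from $x$ to $(\zeta,u)$ is bi-Lipschitz with constant $\lambda^{O(1)}$, and $|\tilde N-N|\le\lambda^{O(1)}\eta$ by Step~2. Near $p_j$ the Lipschitz constant of $\mathcal N$ is $1+O(1/(1+w_j))$. The product of these constants is $\lambda^{O(1)}$. If $c_1$ is large, the $\tilde N$-orbit of $\tilde x$ thus stays within distance $\lambda^{-3}$ of the given orbit for $k$ steps, and ends at an approximate zero.

\emph{Step 6: all directions.} For every regular direction we have found a subset of $S(\alpha)$, of volume at least \eqref{Eq:OneDirection}, on which $g$ makes an angle less than $\arctan r$ with that direction. The directions within this angle of a given one have $\sigma$-measure at most $r^{2n-2}$. Integration over $\sigma$ proves the lemma.
\end{proof}

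\section{Gaussian systems}

We first describe the plan. A Gaussian system varies on the scale $1/\sqrt d$, which is the unit of our charts, while a typical Newton step has length about $1/d$. In Section~\ref{Sec:Regular} we show that most directions at most roots are regular. This suffices for Theorem~\ref{Thm:One}.

For Theorem~\ref{Thm:Main}, the channels of Lemma~\ref{Lem:Channel} are too short: they account for about $\sqrt d$ steps, and we need about $d$. In Section~\ref{Sec:Far} we show that $N_f$ nearly preserves a measure, so that the backward orbits of \emph{most} points can be followed for that long. A channel is very thin, however, and might lie entirely in the exceptional set. To exclude this, we create a root at a given point $\alpha$ by a local modification of an unconditioned system. The channel of the new root fills a definite part of the slab $Z(\alpha)$. The slab does not depend on the system, so most of its points are not exceptional for the unconditioned system. Finally, their backward orbits are too far from $\alpha$ to feel the modification.

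We use the Kac--Rice formula with weights \cite[Chapter~6]{AW}, stating it each time in the form needed. As our spaces of polynomials have finite dimension, it is an instance of the coarea formula and holds for all measurable nonnegative weights. We also use that for a $k\times k$ matrix $Y$ with independent standard complex Gaussian entries, $|\det Y|^2$ is a product of independent Gamma variables with parameters $1,\dots,k$. In particular
\begin{equation}\label{Eq:Det}
\E|\det Y|^2=k!,\qquad \E|\det Y|^4=k!\,(k+1)!.
\end{equation}

\subsection{Distribution of the regular directions}\label{Sec:Regular}

By unitary invariance, the components of $g$ are independent in every chart, with covariance $(1+\langle x,x'\rangle/d)^d$. From now on $Q$ exceeds a large absolute constant.

\begin{lemma}[Upper Bound]\label{Lem:Sup}
If $G$ is a centered complex Gaussian polynomial with $\E|G|^2\le\eta^2\kappa^2$ on $B_{4R}$, then $\Prob(\|G\|>\eta R)\le e^{-R}$.
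\end{lemma}

\begin{proof}
We may take $\eta=1$. For $x\in B_{3R}$, the function $\exp(|G|^2/8\kappa(x)^2)$ is subharmonic, and $\kappa\le2\kappa(x)$ on the ball of radius $1/8R$ about $x$. Hence $\exp(\|G\|^2/8)$ is at most $(32R^2)^{2n}$ times the mean of $\exp(|G|^2/2\kappa^2)$ over $B_{4R}$. This mean has expectation at most $2$. Now use Markov's inequality and $n\le R$.
\end{proof}

\begin{lemma}[Most Directions Are Regular]\label{Lem:Regular}
There are absolute constants $2\le c_2<c_3$ such that the following holds for $R=Q^{c_2}$, $P=Q^{c_3}$, $d\ge P^4$ and any fixed direction.
\begin{enumerate}
\item[(a)] The expected number of roots in $B_R$ at which the direction is not regular is at most $R^{2n}/Q$.
\item[(b)] The expected sum of its weights over the roots in $B_R$ is at least $R^{2n}/P$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take the direction $e_1$. The roots are the zeros of $g_1$ on the curve $\cC=\{\hat g=0\}$, which is almost surely smooth and is independent of $g_1$.

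\emph{Step 1: averages over the curve.} Let $\omega$ be the measure on $\cC$ obtained by pulling back area under $t$. For $F=F(x,\hat g)\ge0$, the Kac--Rice formula in the hyperplanes $t=\text{const}$ gives
\begin{equation}\label{Eq:KRCurve}
\E\int_\cC F\,d\omega=\int\E\bigl[F\,|\det D_y\hat g|^2\bigm|\hat g(x)=0\bigr]\frac{d\vol(x)}{(\pi\kappa^2)^{n-1}} .
\end{equation}
Given $\hat g(x)=0$, the rows of $D\hat g/\kappa$ are independent Gaussian vectors. Their covariance has the eigenvalue $(1+|x|^2/d)^{-1}$ with multiplicity $n-1$, and the eigenvalue $(1+|x|^2/d)^{-2}$. For $x\in B'$, the density of this matrix is thus at most twice the standard Gaussian density. Put
\[
\chi=(\kappa+\|D\hat g\|)\,\|(D_y\hat g)^{-1}\|\ge1,\qquad
\Psi=\frac{|\det D_y\hat g|^2}{(n-1)!\,\kappa^{2n-2}} .
\]
Weight a standard Gaussian matrix $Y$ of size $n-1$ by $|\det Y|^2/(n-1)!$. Then the squared distance of each row from the span of the others is a Gamma variable with parameter $2$. The reciprocals of these squares add up to at least $\|Y^{-1}\|^2$, so $\|Y^{-1}\|^{7/2}$ has weighted mean at most $n^{O(1)}$. By H\"older's inequality and \eqref{Eq:Det}, the same bound holds for $\chi^3$ and $\Psi$. Since $\vol B'\le e^2\pi^nR^{2n}/n!$, we get
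\begin{equation}\label{Eq:Moments}
\E\int_{\cC\cap B'}(\chi^3+\Psi)\,d\omega\le Q^cR^{2n},
\end{equation}
where $c$ is absolute and independent of $c_2$ and $c_3$.

\emph{Step 2: paths on the curve.} For $p\in\cC\cap B_R$, let $\gamma_p$ be the lift of $s\mapsto t(p)+s$ to $\cC$ that starts at $p$. We continue it for $s\le Q$ as long as it stays in $B'$ and $\chi$ is finite. Its speed is at most $2\chi$. Put $M=Q^{c_2-2}$, and suppose that
\begin{equation}\label{Eq:Good}
\|\hat g\|\le nR,\qquad\chi(p)\le M,\qquad\int\chi(\gamma_p(s))^3\,ds\le M .
\end{equation}
Then the path has length at most $2M<R/n$, so it cannot reach $\partial B'$. The function $1/\chi$ is Lipschitz with constant $R^{O(1)}$. Hence $|d\chi/ds|\le R^{O(1)}\chi^3$, and $\chi\le R^{O(1)}$ along the path. So $\gamma_p$ is defined on all of $[0,Q]$. Call $p$ \emph{good} if \eqref{Eq:Good} holds and $\Psi(\gamma_p(Q))\le M$, and \emph{bad} otherwise.

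For each $s$, the map $p\mapsto\gamma_p(s)$ is injective and preserves $\omega$. So \eqref{Eq:Moments} and Markov's inequality apply to the three conditions that involve $M$. For the condition on $\|\hat g\|$ we use \eqref{Eq:KRCurve}, the Cauchy--Schwarz inequality, and Lemma~\ref{Lem:Sup} for the conditioned polynomials. Altogether the bad points have expected $\omega$-measure at most $4Q^{c+1}R^{2n}/M$. The area of $\cC$ is at most $4\chi^2\omega$. By H\"older's inequality and \eqref{Eq:Moments}, the expected area of the bad points is at most $R^{2n}/2Q$ if $c_2$ is large.

\emph{Step 3: the remaining equation.} Given $\hat g$, the Kac--Rice formula on $\cC$ reads
\[
\E\Bigl[\sum_\alpha F(\alpha,g_1)\Bigm|\hat g\Bigr]=\int_\cC\E_p\bigl[F(p,g_1)\,|\xi|^2\bigr]\,d\iota(p).
\]
Here $\E_p$ refers to $g_1$ conditioned on $g_1(p)=0$, and $\xi$ is the derivative of $g_1$ along $\cC$ at $p$, normalized to have variance $1$ under $\E_p$. The intensity $\iota$ is at most the area, and
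\[
\E\,\iota(\cC\cap B_R)=d^n\mu(\Phi(B_R))=R^{2n}(1+R^2/d)^{-n}\in[R^{2n}/2,R^{2n}].
\]

Fix a good point $p$, and let $\eta_s$ be the value of $g_1/\kappa$ at $\gamma_p(s)$. Its variance under $\E_p$ is
\[
v_s=1-\cos^{2d}\dist_{FS}(p,\gamma_p(s))\ge1-e^{-s^2/2}\ge s^2/3Q^2 .
\]
For $k=0$ and $k=n-1$, let $\Prob_k$ be the conditioned law reweighted by $|\xi\eta_Q^k|^2$. Decomposing $\xi$ into a multiple of $\eta_Q$ and an independent part, we find
\begin{equation}\label{Eq:Normalizer}
\E_p|\xi\eta_Q^k|^2\ge k!\,v_Q^k\ge k!/2 .
\end{equation}
Also $\E_p|\xi\eta_Q^k|^4\le(2k+2)!$. By the Cauchy--Schwarz inequality and Lemma~\ref{Lem:Sup}, $\Prob_k(\|g_1\|>R)\le e^{O(n)-R/2}$.

Under $\Prob_k$, the variable $\zeta=\eta_s/\sqrt{v_s}$ has density at most $1/\pi$. Indeed, complete $\zeta$ to independent standard Gaussian coordinates $(\zeta,\zeta')$ and write $\xi\eta_Q^k=\sum_jp_j(\zeta')\zeta^j$. Then
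\[
\Bigl|\sum_jp_j\zeta^j\Bigr|^2e^{-|\zeta|^2}\le\sum_jj!\,|p_j|^2,
\]
and the mean of the right-hand side is $\E_p|\xi\eta_Q^k|^2$. It follows that $\Prob_k(|\eta_s|<2s/P)\le12Q^2/P^2$.

If $\|g_1\|\le R$, then $s\mapsto\eta_s$ has second derivative bounded by $R^{O(1)}$. Since $\eta_0=0$, the quotient $\eta_s/s$ is then Lipschitz with constant $R^{O(1)}$. A union bound over $PR^{O(1)}$ equally spaced values of $s$ gives, for large $c_3$,
\[
\Prob_k(e_1\text{ is not regular at }p)\le e^{O(n)-R/2}+R^{O(1)}/P\le1/2Q .
\]
With $k=0$, this and Step~2 prove (a). For (b), a regular direction at a good point has $J\ge|\eta_Q|^{2n-2}/((n-1)!\,M)$. Taking $k=n-1$ and using \eqref{Eq:Normalizer}, we get $\E_p[J|\xi|^2]\ge1/4M$. The good points have expected $\iota$-measure at least $R^{2n}/4$, and (b) follows.
\end{proof}

In the rest of Section~3 we take $R=Q^{c_2}$ and $P=Q^{c_3}$.

\subsection{Finding one root}\label{Sec:One}

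\begin{proof}[Proof of Theorem~\ref{Thm:One}]
Let $Q$ be the largest of $n$, $1/\delta$ and a large absolute constant. Let $\lambda=P^{c_4}$ with a large absolute constant $c_4$, and $\rho=\lambda\sqrt d/(d-1)$. If $d\ge4\lambda^2$, then $\rho\le1$ and \eqref{Eq:Standing} holds. The sphere $|z|=\rho$ has dimension at least $3$. It therefore contains $\lceil\lambda^{5/2}\rceil$ points whose mutual distances are at least a constant times $\lambda^{1/6}/\sqrt d$. The Fubini--Study balls $D_i$ of radius $2\lambda^{1/7}/\sqrt d$ about these points are disjoint. In the chart at the $i$-th point choose $x_i$ uniformly in $B_{(1+2/n)R}$, independently of everything else. These are our starting points.

The sets $S(\alpha)$ of different roots are disjoint, and $\vol B_{(1+2/n)R}\le e^4\pi^nR^{2n}/n!$. By Lemmas~\ref{Lem:Channel} and~\ref{Lem:Regular}(b), the probability that $x_i$ is captured by some root is at least $P^{-O(1)}\lambda^{-2}\ge\lambda^{-9/4}$.

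To decouple these events, represent $f$ as
\[
f(z)=\binom{n+d}{n}^{1/2}\int(1+\langle z,w\rangle)^de^{-\varphi(w)}\,dW(w),
\]
where $W$ is a $\C^n$-valued Gaussian white noise with intensity $\mu$. Let $f^{(i)}$ be the same integral over $D_i$. These polynomial systems are independent. We have $\int\cos^{2k}\dist_{FS}(z,w)\,d\mu(w)=\binom{n+k}n^{-1}$. Taking $k=\lfloor d/2\rfloor$, we see that on the ball $B_{4R}$ of the $i$-th chart each component of $(f-f^{(i)})e^{-\varphi}$ has variance at most
\[
\binom{n+d}{n}\binom{n+k}{n}^{-1}\cos^d\frac{\lambda^{1/7}}{\sqrt d}\le2^n\exp(-\lambda^{2/7}/2).
\]
Let $g$ and $g^{(i)}$ represent $f$ and $f^{(i)}$ in this chart, and put $\eta=\lambda^{-c_1}/2$. By Lemma~\ref{Lem:Sup}, $\|g-g^{(i)}\|\le\eta$ except with probability $ne^{-R}$.

Let $E_i$ be the event that $x_i$ finds a root in $4\lambda Q$ steps for every system $\tilde g$ with $\|\tilde g-g^{(i)}\|\le\eta$. The $E_i$ are independent. By the definition of capture,
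\[
\Prob(E_i)\ge\lambda^{-9/4}-ne^{-R}\ge\lambda^{-9/4}/2 .
\]
So the probability that no $x_i$ finds a root of $f$ in $4\lambda Q$ steps is at most
\[
\exp(-\lambda^{1/4}/2)+2\lambda^{5/2}ne^{-R}\le\delta .
\]
By Fubini's theorem, some fixed choice of the $x_i$ satisfies the same bound. Since $\lambda\le(n/\delta)^{O(1)}$, the theorem follows.
\end{proof}

\subsection{Orbits away from the roots}\label{Sec:Far}

Now $n$ is fixed, constants may depend on $n$, and $d$ is large. We assume that
\begin{equation}\label{Eq:Range}
\log d\le Q\le d^{1/C_0},
\end{equation}
where the constant $C_0$ will be chosen last. We write $X\lesssim Y$ if $X\le Q^CY$ with $C$ depending only on $n$. We work in the shells
\[
\cA_0=\{1/2Q\le|z|\le2Q\}\subset\cA=\{1/4Q\le|z|\le4Q\},
\]
on which $\mu$ and $\vol$ agree up to factors $\lesssim1$.

Let $h$ be a Gaussian system. Call it \emph{moderate} if $|h|\le nRe^\varphi$ everywhere. Projective space is covered by $O(d^n)$ balls $\Phi(B_R)$, and $R\ge\log^2d$. So by Lemma~\ref{Lem:Sup}, $h$ is moderate with probability at least $1-1/d$. Define
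\[
a=|h|e^{-\varphi},\qquad b=d^{-(n+1)/2}|\det Dh|\,e^{-n\varphi},\qquad
\beta=\frac1d\Bigl(\frac1{a^2}+\frac{a^2}{b^4}\Bigr).
\]
Let $\Pi$ be the orthogonal projection onto $\C h(z)$. We use the measure and the metric
\[
d\nu=\Theta\,d\vol,\quad \Theta=\frac{|\det Dh|^2}{|h|^{2n}}=\frac{d^{n+1}b^2}{a^{2n}},\qquad
|\xi|_z=\frac{|(I-\Pi+d^{-1/2}\Pi)Dh(z)\xi|}{|h(z)|} .
\]
The time-one map $\phi$ of the Newton flow $\dot z=-Dh^{-1}h$ satisfies $h\circ\phi=h/e$, so it preserves both. The quantity $\beta$, typically of order $1/d$, measures how far $N_h$ is from doing the same.

\begin{lemma}[One Step]\label{Lem:Step}
There is a constant $C_1$ with the following property. Let $h$ be moderate, $z\in\cA$ and $\beta(z)\le Q^{-C_1}$. Then $z$ has a preimage $\psi(z)$ under $N_h$ such that, for $w=z$ and for $w=\psi(z)$:
\begin{enumerate}
\item[(a)] $1/2\le\varphi(w)-\varphi(N_hw)\le2$, and $a\ge1/d$ at $w$ and at $N_hw$;
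\item[(b)] the Jacobian of $N_h$ at $w$ with respect to $\nu$ differs from $1$ by $\lesssim\beta(z)$;
\item[(c)] the norm of $DN_h(w)$ in the metric above exceeds $1$ by $\lesssim\sqrt d\,\beta(z)^{3/2}$;
\item[(d)] the metrics at $w$ and $N_hw$ are within a factor $d^{C_1}$ of the Euclidean one. On the ball of radius $d^{-C_1}$ about $w$ we have $\|D^2N_h\|\le d^{C_1}$. On this ball also $|N_f-N_h|\le d^{C_1}\eta$, provided that $\eta\le d^{-C_1}$ and that $|f-h|\le\eta e^\varphi$ within distance $d^{-1/2}$ of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $a,b,\beta$ denote the values at $z$. We use the affine coordinate $x$ given by $z+x/\sqrt d$, and write
\[
h(z+x/\sqrt d)=e^{\varphi(z)}\theta(x)G(x),\qquad
\theta(x)=\Bigl(1+\frac{\langle x,z\rangle}{\sqrt d\,(1+|z|^2)}\Bigr)^d .
\]
For $|x|\le1$, the formula for $\dist_{FS}$ gives
\begin{equation}\label{Eq:Phi}
\varphi(z+x/\sqrt d)=\varphi(z)+\log|\theta(x)|+O(|x|^2).
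\end{equation}
So $G$ and its first two derivatives are $\lesssim1$ on $|x|\le1/2$. The form $\ell=D\log\theta$ satisfies $|\ell|\le\sqrt d$ and $|D\ell|\le2$. The Newton map is $x\mapsto x-X(x)$, where
\[
X=\frac{\operatorname{adj}(DG)\,G}\Delta,\qquad
\Delta=\det(DG+G\otimes\ell)=\det DG+\ell(\operatorname{adj}(DG)\,G).
\]
We have $|G(0)|=a$, $|\Delta(0)|=b\sqrt d$ and $|D\Delta|\lesssim\sqrt d$. From $\beta\le1$ we get $a,b\ge d^{-1/2}$, and then $b\lesssim a\lesssim1$. Hence, for $r=b/Q^C$ with a suitable $C$, both $|G|$ and $|\Delta|$ stay within a factor $2$ of their central values on $|x|\le r$. On this ball
\[
|X|/r\lesssim a/(b^2\sqrt d)\le\sqrt\beta ,
\]
which is small if $C_1$ is large. By the Cauchy estimates, $\|DX\|\lesssim\sqrt\beta$ on $|x|\le3r/4$. So $x=X(x)$ has a unique solution in $|x|\le r/8$, and this is $\psi(z)$. Comparing the Euler step with the flow on $|x|\le r/2$, and using the Cauchy estimates again, we obtain
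\begin{equation}\label{Eq:Flow}
|N_h-\phi|\lesssim r\beta,\qquad\|DN_h-D\phi\|\lesssim\beta\qquad\text{on }|x|\le r/4 .
\end{equation}

We have $\ell(X)=1-\det DG/\Delta$, and $|\det DG/\Delta|\lesssim1/(b\sqrt d)\lesssim\sqrt\beta$. Together with \eqref{Eq:Phi} this gives (a). Next, $\Theta=d^n|\Delta|^2/|G|^{2n}$, so $|D\log\Theta|\lesssim1/b$. As $\phi$ preserves $\nu$, (b) follows from \eqref{Eq:Flow}.

In the coordinate $x$ the metric is $|Y(x)\xi|$, where
\[
Y=\bigl((I-\Pi+d^{-1/2}\Pi)DG+d^{-1/2}G\otimes\ell\bigr)/|G| .
\]
We have $\|Y\|\lesssim1/a$ and $\|DY\|\lesssim1/a^2$. Moreover $|\det Y|\gtrsim b/a^n$, so $\|Y^{-1}\|\lesssim a/b$. Since $\phi$ is an isometry, \eqref{Eq:Flow} shows that the norm in (c) exceeds $1$ by
\[
\lesssim\Bigl(\frac{r\beta}{a^2}+\frac\beta a\Bigr)\frac ab\lesssim\frac\beta b\lesssim\frac{a\beta}{b^2}\le\sqrt d\,\beta^{3/2}.
\]
Finally, $a$, $b$ and $r$ lie between fixed powers of $d$, and replacing $h$ by $f$ changes $G$ and $DG$ by $O(\eta)$. So (d) follows from the formula for $X$.
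\end{proof}

Let $M$ be a large power of $Q$, to be fixed in Section~\ref{Sec:Main}. The constants in $\lesssim$ do not depend on this power. We choose $C_0$ so large that $M\le d^{1/10}$, and put $T=\lfloor d/M^2\rfloor$.

\begin{definition}[Tame Points]
For moderate $h$, a point $z\in\cA_0$ is \emph{tame} if its backward orbit $z_0=z$, $z_{i+1}=\psi(z_i)$ satisfies
\begin{equation}\label{Eq:Tame}
\sum_{i<j}\beta(z_i)\le Mj/d\qquad\text{for }j=1,\dots,T .
\end{equation}
Let $\cW$ be the set of points of $\cA_0$ that are not tame. If $h$ is not moderate, let $\cW=\cA_0$.
\end{definition}

The definition is to be read inductively. If \eqref{Eq:Tame} holds up to $j$, then the sum is at most $1/M$, so $z_j$ is defined. By Lemma~\ref{Lem:Step}(a), $0\le\varphi(z_j)-\varphi(z)\le2T$. Hence $|z|\le|z_j|\le\frac32|z|$ and $z_j\in\cA$. By Lemma~\ref{Lem:Step}(b), the injective map $\psi^j$ distorts $\nu$ at $z$ by a factor of at most $2$.

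\begin{lemma}[Most Points Are Tame]\label{Lem:Tame}
We have $\E\,\mu(\cW)\lesssim M^{-1/2}$.
\end{lemma}

\begin{proof}
Fix $z\in\cA$ and keep the notation of the last proof. The vector $G(0)$ is standard Gaussian. The matrix $DG(0)$ is independent of it, and becomes standard Gaussian after a linear change of $x$ with distortion $\lesssim1$. Condition on $G(0)$ and rotate it to $ae_1$. Up to factors $\lesssim1$, the variable $db^2=|\Delta(0)|^2$ is then distributed as
\[
|\xi+a\ell_0|^2\,\gamma_1\cdots\gamma_{n-1}.
\]
Here $\xi$ is a standard Gaussian vector, $\ell_0$ is a fixed vector with $\sqrt d\lesssim|\ell_0|\lesssim\sqrt d$, and $\gamma_j$ is a Gamma variable with parameter $j$; all are independent. Since $n\ge2$, the function $|\cdot|^{-2}$ is superharmonic, so $\E|\xi+a\ell_0|^{-2}\le|a\ell_0|^{-2}$. Using $\Prob(\gamma_1\le s)\le s$ and $\E\gamma_j^{-1}\le1$ for $j\ge2$, we get
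\begin{equation}\label{Eq:SmallBall}
\Prob(b\le s\mid a)\lesssim s^2/a^2,\qquad \E[b^2\mid a]\lesssim a^2+1/d .
\end{equation}

Let $\bar\beta=\min(1,\beta)$. Then
\[
\bar\beta b^2\le\min\Bigl(1,\frac1{da^2}\Bigr)b^2+\min\Bigl(b^2,\frac{a^2}{db^2}\Bigr).
\]
By \eqref{Eq:SmallBall}, the first term has conditional mean $\lesssim1/d$. The second is at most $1/d$ if $b\ge a$, and at most $a^2/d^2$ if $b\le a/d$. Each of the $O(\log d)$ dyadic ranges in between contributes $\lesssim1/d$ to its conditional mean. Since $\E[(1+a^2)a^{-2n};\,a\ge1/d]=O(\log d)$, we conclude that
\[
I:=\int_{\cA\cap\{a\ge1/d\}}\bar\beta\,d\nu\qquad\text{satisfies}\qquad\E I\lesssim d^n .
\]

Let $h$ be moderate. Consider the points of $\cA_0$ with $a\ge1/d$ for which \eqref{Eq:Tame} first fails at some $j\in(2^{k-1},2^k]$. They satisfy $\sum_{i<j}\bar\beta(z_i)>M2^{k-1}/d$, because $Mj/d<1$. For each $i<2^k$, the integral of $\bar\beta(z_i)\,d\nu$ over those of them with $j>i$ is at most $2I$. So these points have $\nu$-measure at most $4dI/M$. Summing over $k$ and taking expectations, we find that moderate systems contribute $\lesssim d^{n+1}/M$ to the expected $\nu$-measure of $\cW\cap\{a\ge1/d\}$.

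This proves the required bound for the part of $\cW$ where $a\ge1/d$ and $\Theta\ge d^{n+1}M^{-1/2}$. By \eqref{Eq:SmallBall}, a given point violates one of these two inequalities with probability $\lesssim M^{-1/2}$. Systems that are not moderate contribute at most $1/d$.
\end{proof}

\subsection{Proof of the main theorem}\label{Sec:Main}

Choose a maximal set of centers in $\{1/Q\le|z|\le Q\}$ with mutual Fubini--Study distances at least $\arctan(R/\sqrt d)$. There are $O(d^n/R^{2n})$ of them. Their balls $\Phi(B_R)$ cover this shell, and their balls $\Phi(B_{2R})$ lie in $\cA_0$ and have bounded overlap. All these charts satisfy \eqref{Eq:Standing}. Assign to each point $\alpha$ of the shell one chart with $\alpha\in\Phi(B_R)$, and use it to define $Z(\alpha)$ and, if $\alpha$ is a root, $S(\alpha)$. The condition $z\in Z(\alpha)$ confines $t(\alpha)$ to a disk of area $\lesssim1/d$. Hence
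\begin{equation}\label{Eq:Slab}
\mu\{\alpha: z\in Z(\alpha)\}\lesssim d^{-n-1}\qquad\text{for every }z .
\end{equation}
Moreover, \eqref{Eq:Chart} gives
\begin{equation}\label{Eq:Height}
|\varphi(z)-\varphi(\alpha)-\sqrt d\,\rho Q|\lesssim1\qquad\text{for }z\in Z(\alpha).
\end{equation}

A Gaussian system conditioned to vanish at $\alpha$ can be written as
\[
f^\alpha(z)=h(z)-h(\alpha)\Bigl(\frac{1+\langle z,\alpha\rangle}{1+|\alpha|^2}\Bigr)^d .
\]
Let $U(\alpha)$ denote the set of points that find $\alpha$ in $d$ steps. In the next lemma, $S(\alpha)$ and $U(\alpha)$ refer to $f^\alpha$, while $\cW$ refers to $h$.

\begin{lemma}[Extending a Channel]\label{Lem:Extend}
We have $\mu(U(\alpha))\gtrsim dM^{-n-3}\mu(S(\alpha)\setminus\cW)$.
\end{lemma}

\begin{proof}
We may assume that $h$ is moderate. Let $z\in S(\alpha)\setminus\cW$. We first show that the points $z_0,\dots,z_T$ of its backward orbit under $N_h$ lie in $U(\alpha)$.

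By \eqref{Eq:Height} and Lemma~\ref{Lem:Step}(a), $\varphi(z_i)-\varphi(\alpha)\ge(\sqrt d\,\rho Q+i)/2$. As a function of $\dist_{FS}(0,\cdot)$, the function $\varphi$ has derivative at most $2d\rho$ on the ball of radius $2\rho$, which contains all these points. Therefore
\[
\sqrt d\,\dist_{FS}(z_i,\alpha)\ge\frac Q4+\frac i{4Q\sqrt d}.
\]
Now $|f^\alpha-h|\le nRe^\varphi\cos^d\dist_{FS}(\cdot,\alpha)$. Within distance $d^{-1/2}$ of $z_i$ this is at most $\eta_ie^\varphi$, where
\[
\eta_i=nR\exp\Bigl(-\frac{Q^2}{50}-\frac{i^2}{32Q^2d}\Bigr).
\]

Start the Newton iteration for $f^\alpha$ at $w_j=z_j$, and call the following points $w_{j-1},\dots,w_0$. Put $e_i=|w_i-z_i|_{z_i}$. By Lemma~\ref{Lem:Step}(c) and (d), there is a constant $C$ such that
\[
e_i\le\bigl(1+1/d+Q^C\sqrt d\,\beta(z_i)^{3/2}\bigr)e_{i+1}+d^C\eta_i
\]
as long as $e_{i+1}\le d^{-C}$. The error made at index $i$ is amplified only by the steps with smaller index. For these, \eqref{Eq:Tame} gives
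\[
Q^C\sqrt d\sum_{l<i}\beta(z_l)^{3/2}\le\frac{M^2i^{3/2}}d\le1+\frac{i^2}{32Q^2d};
\]
for the last inequality, distinguish $i\le\sqrt d$ and $i>\sqrt d$ and use $M\le d^{1/10}$. By induction, all $e_i$ are at most $d^{C+2}e^{-Q^2/50}$. Since $Q\ge\log d$, this is smaller than any fixed power of $1/d$ for large $d$. As $z$ is captured, $w_0$ finds $\alpha$ in $4\lambda Q$ steps. So $z_j$ finds $\alpha$ in $T+4\lambda Q\le d$ steps.

It remains to measure these points. From $\beta(z)\le M/d$ we get $a^2\ge1/M$ and $b^4\ge M^{-2}$ at $z$, so $\Theta(z)\gtrsim d^{n+1}/M$. For at least half of the indices $j<T$ we have $\beta(z_j)\le2M/d$, and hence $\Theta(z_j)\lesssim d^{n+1}M^n$. For these $j$, the volume Jacobian of $\psi^j$ at $z$ is at least $\Theta(z)/2\Theta(z_j)\gtrsim M^{-n-1}$. Thus
\[
\sum_{j<T}\mu\bigl(\psi^j(S(\alpha)\setminus\cW)\bigr)\gtrsim TM^{-n-1}\mu(S(\alpha)\setminus\cW).
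\]
If $\psi^j(z)=\psi^{j'}(z')$ with $j<j'$, then $z=\psi^{j'-j}(z')$. By \eqref{Eq:Height} and Lemma~\ref{Lem:Step}(a), this forces $j'-j\lesssim1$. So each point belongs to $\lesssim1$ of the sets in the sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
We discard three classes of roots, each of expected size $O(d^n/Q)$.

The first class consists of the roots outside $\{1/Q\le|z|\le Q\}$; the complement of this shell has $\mu$-measure at most $1/Q$.

The second consists of the roots at which the regular directions have $\sigma$-measure less than $1/2$. By Lemma~\ref{Lem:Regular}(a), each chart contains on average at most $2R^{2n}/Q$ of these. A regular direction has $J\gtrsim1$. So by Lemma~\ref{Lem:Channel} there is a constant $C_2$, independent of $M$, such that all remaining roots satisfy
\begin{equation}\label{Eq:HasChannel}
\mu(S(\alpha))\ge2Q^{-C_2}d^{-n-1}.
\end{equation}

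The third class consists of the roots in the shell that satisfy \eqref{Eq:HasChannel} but have $\mu(U(\alpha))<M^{-n-4}d^{-n}$. Let $F(f,\alpha)$ be its indicator function. The Kac--Rice formula gives
\[
\E\sum_\alpha F(f,\alpha)=d^n\int\E\bigl[F(f^\alpha,\alpha)\,Y_\alpha\bigr]\,d\mu(\alpha),\qquad
Y_\alpha=\frac{|\det Df^\alpha(\alpha)|^2}{\E|\det Df^\alpha(\alpha)|^2},
\]
and $\E Y_\alpha^2=n+1$ by \eqref{Eq:Det}. If $M$ is a large power of $Q$, then by Lemma~\ref{Lem:Extend} the equality $F(f^\alpha,\alpha)=1$ implies $\mu(Z(\alpha)\cap\cW)\ge Q^{-C_2}d^{-n-1}$. On the other hand, \eqref{Eq:Slab} and Lemma~\ref{Lem:Tame} give
\[
\int\E\,\mu(Z(\alpha)\cap\cW)\,d\mu(\alpha)\lesssim d^{-n-1}M^{-1/2}.
\]
By the inequalities of Markov and Cauchy--Schwarz, the third class has expected size $\lesssim d^nM^{-1/4}$. We fix the power $M$ so that this is at most $d^n/Q$, and then we fix $C_0$.

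Now take $Q=\delta^{-2}\log d$. If the constant $C$ in the theorem is large, then $A\le d$ implies that $d$ is large, that \eqref{Eq:Range} holds, and that $A\ge QM^{n+4}$. Every root that was not discarded satisfies (a). The probability that all starting points miss its set $U(\alpha)$ is at most $e^{-Q}$. So the expected number of roots that violate (a) or (b) is $O(d^n/Q)$, which is at most $\delta^2d^n$. Markov's inequality completes the proof.
\end{proof}

\begin{remark}\label{Rem:Optimal}
For fixed $\delta$ and large $d$, the bounds in Theorem~\ref{Thm:Main} can be improved by powers of $\log d$ at most. For the measure in (a) and the number of starting points this is clear, because the basins are disjoint.

For the number of steps, note that $N_h$ is injective on the set of points to which Lemma~\ref{Lem:Step} applies. Indeed, two such points with the same image lie near the center of the larger of their two balls $|x|\le r$, where $DN_h$ is close to the identity. So Lemma~\ref{Lem:Tame} holds, with the same proof, for forward orbits. Each of the first $T$ steps of a tame forward orbit lowers $\varphi$ by at least $1/2$, and thus has length at least $1/d$. Hence none of its first $T/2$ points is an approximate zero. Take $Q=A^2$, and $M$ so large that $\E\,\mu(\cW)\le1/Q$. Then on average only $O(d^n/A)$ of our starting points find a root in $T/2\ge d/A^{O(1)}$ steps.
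\end{remark}

\section{The worst case}

\begin{proof}[Proof of Theorem~\ref{Thm:Worst}]
For $(t,y)\in\C\times\C^{n-1}$ consider
\[
F(t,y)=\bigl(t^d-1,\ y_1^d-t^{d-1}y_1,\ \dots,\ y_{n-1}^d-t^{d-1}y_{n-1}\bigr).
\]
This system has $d^n$ simple roots, with all coordinates in the closed unit disk. Exactly $d$ of them lie on the line $y=0$. With $\theta=(d-1)/d$ and $v_i=y_i/t$, its Newton map is
\[
t\mapsto N_0(t)=\theta t\Bigl(1+\frac1{(d-1)t^d}\Bigr),\qquad
y_i\mapsto\theta y_i\Bigl(1+\frac1{t^d(dv_i^{d-1}-1)}\Bigr).
\]
The line $y=0$ is invariant. While $|t|\ge2$ and $|v_i|\le1/2d$, each step multiplies $v_i$ by $1+O(|t|^{-d})$, and $|t|$ decreases geometrically. So an orbit that starts with small $v$ changes $v$ by a bounded factor only, as long as it stays in $|t|\ge2$.

The map $N_0$ is the Newton map of $t^d-1$. Its critical points are the roots and, for $d>2$, the point $0$, which maps to the repelling fixed point $\infty$. So the basins of the roots form the whole Fatou set, and their union $\mathcal B$ is open and dense. By linearization at $\infty$, the limit $\Psi(w)=\lim_kN_0^k(\theta^{-k}w)$ is a meromorphic function on $\C^*$, with $\Psi(\theta w)=N_0(\Psi(w))$ and $\Psi(w)\sim w$ at $\infty$; see \cite{Mi} for these facts. Hence $\Psi^{-1}(\mathcal B)$ is open and dense. We may therefore choose $c\ne0$ with $\Psi(cz_1)\in\mathcal B$ for all $z\in\mathcal S$ with $z_1\ne0$. Put
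\[
f(z)=F(c\,\theta^{-k}z_1,\ 2nz_2,\dots,2nz_n).
\]
For large $k$, all roots of $f$ are in the unit ball. The maps $N_f$ and $N_F$ are linearly conjugate.

At points with $z_1=0$ the Newton map is undefined. For any other $z\in\mathcal S$, fix a large $j$ and let $k\to\infty$. The corresponding orbit of $N_F$ starts with $v\to0$, and it stays in $|t|\ge2$ for $k-j$ steps. Its position after these steps thus tends to $(\Psi(\theta^{-j}cz_1),0)$. This point is in the basin of a root on the line $y=0$, and that basin is open in $\C^n$. So for large $k$, every orbit starting in $\mathcal S$ is undefined or converges to one of these $d$ roots.
\end{proof}

\end{document}
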